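# DIVERGENCE OF THE SECULAR PLANETARY SERIES AT EVERY NONRESONANT RATIO OF MEAN MOTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The secular Hamiltonian of the Sun–Jupiter–Saturn problem, expanded in the masses and eccentricities at fixed semi-major axes, is proved to diverge. The proof applies to every irrational ratio of the mean motions, with no exceptional set, and it covers the true masses. For an explicit sequence of integers $q$, the normal-form coefficient of degree $2q-2$ has a pole in the mass parameter at distance $O(q^{-2})$ from the origin. Its radius of convergence is determined asymptotically. The resonant normal form that retains the great inequality diverges as well.

## INTRODUCTION

Much of what is known about the long-term motion of the planets comes from averaging over the mean longitudes. The averaged, or secular, Hamiltonian is computed at fixed semi-major axes as a series in the masses, eccentricities and inclinations. Low orders of this series underlie both semi-analytic theories (Laskar, 1988) and computer-assisted stability studies (Locatelli and Giorgilli, 2000).

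The best-known obstacle is the Great Inequality (GI), the 2:5 near-commensurability of Jupiter and Saturn. Varadi, Ghil and Kaula (1993) carried the expansion to the third order in the masses and the eighth degree in eccentricities and inclinations. They found evidence of nonconvergence, traced it to the GI, and suggested that a resonant normal form would restore convergence. Resonant and nonresonant second-order theories have since been compared numerically by Alnajjarine *et al.* (2025).

The rigorous results known to us do not decide the question. The divergence argument of Poincaré (1893, Chap. XIII) needs the actions to vary, and leaves open what happens at a prescribed value. Kolmogorov's method gives convergence, but it fixes the frequencies and not the actions (Moser, 1967). Divergence of a normal form itself is known for generic Hamiltonians (Pérez-Marco, 2003; Krikorian, 2022) and for specially constructed ones (Gong, 2012; Fayad, 2023). Garay and van Straten (2026) describe normal forms by expansions with poles on the resonances. For a given system, however, one must still show that the poles are really present.

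We show this for the three-body problem, at prescribed masses and semi-major axes. As the perturbation is switched on, the frequencies cross infinitely many commensurabilities of high order. We prove that infinitely many of them produce poles. The nonconvergence seen by Varadi *et al.* is therefore real, but retaining the GI does not remove it.

The difficulty is that the crossings lie outside the range where first-order resonant coefficients, such as those studied by Falcolini and Zaccaria (2025), can be trusted. We replace first-order theory by a positivity argument that holds to all orders. Two of our ingredients are old. Locating the dominant complex singularity of the disturbing function goes back to Poincaré (1892, Chap. VI). Positivity of Taylor coefficients is the standard tool for the semistandard map (Greene and Percival, 1981; Davie, 1994). The new step is to show that positivity survives, up to controlled errors, in the full equations of motion.

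## AN EXAMPLE OF A RESONANCE THAT CANNOT CANCEL

The mechanism is visible in a map of semistandard type,

$$\nu'=\nu+\frac{\kappa\mu}{2\pi i}\,\frac{X}{1-X},\qquad X'=\Lambda Xe^{-2\pi i\nu'},\qquad \Lambda=e^{-2\pi ip/q},$$

with $p,q$ coprime. We look for an invariant curve $X=se^{U(s)}$, $\nu=\nu(s)$, on which the map acts by $s\mapsto\Lambda s$. Writing a subscript $m$ for the coefficient of $s^m$, we get

$$|1-\Lambda^m|^2\,U_m=\kappa\mu\,(X+X^2+\cdots)_m .$$

If $\kappa\mu>0$, induction gives $U_m>0$ for $0<m<q$. At $m=q$ the left side vanishes and the right side is positive, so the curve does not exist.

When $\mu\sim q^{-2}$, some of the $U_m$ are at least of order one, and the right side is far from its first-order value. The argument does not notice this. We shall find the same structure in the planetary problem.

## THE SERIES AND THEIR DIVERGENCE

We treat the planar problem. It is the zero-inclination part of the spatial one, so divergence carries over to the spatial series. In canonical heliocentric variables (Laskar and Robutel, 1995),

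$$H=H_0+\mu H_1,\qquad H_1=\frac{\mathbf p_1\cdot\mathbf p_2}{m_0}-\frac{Gm_1m_2}{|\mathbf r_1-\mathbf r_2|}.$$

Here $H_0$ is the sum of two Kepler Hamiltonians, with reduced masses $m_0m_j/(m_0+m_j)$ and mean motions given by $n_j^2a_j^3=G(m_0+m_j)$. The parameter $\mu$ counts the order in the masses, and the physical system is $\mu=1$.

We use Poincaré's variables $L_j,\lambda_j$ and $z_j=\sqrt{\Gamma_j}\,e^{i\varpi_j}$, where $\Gamma_j=L_j(1-\sqrt{1-e_j^2})$. We put

$$\Gamma=\Gamma_1+\Gamma_2,\qquad \alpha=a_1/a_2,\qquad \rho=\frac{n_2}{n_1-n_2}.$$

Fix $L=L^0$, write $\rho_0=\rho(L^0)$, and assume that

$$\alpha^2\le n_2/n_1<1,\qquad n_2/n_1\ \text{is irrational}.\tag{1}$$

The inequalities are mild, since $n_2/n_1$ is close to $\alpha^{3/2}$ for planetary masses. Without irrationality, averaging meets a vanishing divisor.

A formal Lie transformation with rotation-invariant generator removes $\lambda_1,\lambda_2$ from $H$. The result is a *secular Hamiltonian* $\bar H(L,z,\bar z;\mu)$. Any such transformation is allowed below.

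Let $\ell={}_2F_1(\frac12,\frac12;1;\alpha^2)$ and $D=\alpha\,d/d\alpha$. Let $\beta=b^{(2)}_{3/2}/b^{(1)}_{3/2}\in(0,1)$ be the usual ratio of Laplace coefficients. The first-order part of $\bar H$ is classical (Murray and Dermott, 1999):

$$-\frac{Gm_1m_2}{a_2}\Big[\ell+\tfrac12(D^2\ell+D\ell)\,\bar z^{T}\mathsf Mz\Big]+O(|z|^4),\qquad 
\mathsf M=\begin{pmatrix}1/L_1&-\beta/\sqrt{L_1L_2}\\-\beta/\sqrt{L_1L_2}&1/L_2\end{pmatrix}.\tag{2}$$

The matrix $\mathsf M$ has distinct positive eigenvalues $M_1>M_2$ and orthonormal eigenvectors $\mathbf v_1,\mathbf v_2$. The components of $\mathbf v_1$ have opposite signs, and we take the second to be positive. For Jupiter and Saturn this is the mode with frequency $f_6$.

Birkhoff normalization of $\bar H$ gives a series $K(L,J_1,J_2;\mu)$ in the actions of the two modes. Write

$$K(L^0,J_1,0;\mu)=\sum_d K_d(\mu)J_1^d,\qquad 
\rho_j(\mu)=\frac{\partial_{L_2}K+\partial_{J_j}K}{\partial_{L_1}K-\partial_{L_2}K}\bigg|_{L=L^0,\,J=0}.$$

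We shall see that the $\rho_j$ are analytic at $\mu=0$, where both equal $\rho_0$. Put $\rho'=d\rho_1/d\mu$ at $\mu=0$.

**Lemma 1.** *If $L_1\ge L_2$, then $\rho'>0$. For given $\alpha$ and $n_2/n_1$, at most one value of $L_1/L_2$ makes $\rho'$ vanish.*

*Proof.* Equation (2) gives

$$\frac{a_2(n_1-n_2)}{Gm_1m_2}\,\rho'=\frac{2\rho_0D\ell}{L_1}+\frac{2(1+\rho_0)(\ell+D\ell)}{L_2}-\frac{M_1}{2}(D^2\ell+D\ell).\tag{3}$$

The hypergeometric equation $D^2\ell=\alpha^2(D+1)^2\ell$ and (1) give

$$D^2\ell+D\ell=\frac{(1+\alpha^2)D\ell+\alpha^2\ell}{1-\alpha^2}<2(1+\rho_0)(\ell+D\ell).$$

If $L_1\ge L_2$, then $M_1<1/L_1+1/L_2\le2/L_2$, so (3) is positive.

Next, $M_1$ is a linear function of $(1/L_1,1/L_2)$ plus the square root of a positive definite quadratic form. Hence the right side of (3) is concave in $1/L_1$. Being positive for $1/L_1\le1/L_2$, it has at most one zero. ∎

We also consider the *resonant normal form* that retains the multiples of one harmonic $k\cdot\lambda$, with $k$ primitive and $|k_1+k_2|\ge3$. The GI is $k=(2,-5)$. This normal form has the two integrals $L-k\Gamma/(k_1+k_2)$. We fix them at $L^0$, which leaves a series in $\mu$ and the variables $z_j\exp[-ik\cdot\lambda/(k_1+k_2)]$ and their conjugates.

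**Theorem.** *Assume (1) and $\rho'\ne0$. Let $p/q$ run through those continued-fraction convergents of $\rho_0$ for which $(p/q-\rho_0)/\rho'<0$, that is, through every second one. Let $\mu_q<0$ be the small root of $\rho_1(\mu)=p/q$, so that*

$$|\mu_q|=(1+o(1))\frac{|\rho_0-p/q|}{|\rho'|}=O(q^{-2}).$$

*For all large $q$ the following hold.*

*(a) $K_{q-1}(\mu)$ has a simple pole at $\mu_q$. Its Taylor series has radius of convergence $(1+o(1))|\mu_q|$.*

*(b) The part of degree at most $2q-2$ of $\bar H(L^0,z,\bar z;\mu)$ has radius of convergence at most $|\mu_q|$ in $\mu$.*

*(c) Statement (b) also holds for the resonant normal form.*

In particular, at $\mu=1$ there is a degree whose terms are unbounded as the order in the masses grows. This happens for every $z$ outside a proper real algebraic set. Indeed, homogeneous polynomials of fixed degree that stay bounded on a Zariski-dense set have bounded coefficients.

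For Jupiter and Saturn, $\alpha\approx0.55$, $n_2/n_1\approx0.40$ and $L_1/L_2\approx2.5$. The inequalities in (1) and Lemma 1 thus hold with a wide margin.

## RESONANCES AS POLES

Fix the angular momentum $\mathcal C=L_1+L_2-\Gamma$ near $L_1^0+L_2^0$. The reduced system has canonical variables $I=L_1$, $\phi=\lambda_1-\lambda_2$ and $z_je^{-i\lambda_2}$.

At $\mu=0$ the circular motions form a cylinder of periodic orbits. Their transverse multipliers $e^{\pm2\pi i\rho}$ differ from $\pm1$ near $L^0$. By the implicit function theorem the cylinder persists analytically; these are Poincaré's orbits of the first kind.

We make the usual preparations for a normal form near closed orbits (Arnold *et al.*, 2006, Chap. 8). We straighten the cylinder, take action–angle variables on it, and apply Floquet's theorem. This real, exact canonical change gives

$$H=H^{\rm c}(I,\mathcal C,\mu)+\Omega\,(\rho_1J_1+\rho_2J_2)+O(|\zeta|^3),\qquad J_j=\zeta_j\bar\zeta_j,\quad\Omega=\partial_IH^{\rm c}.\tag{4}$$

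The double multipliers split at first order in $\mu$ according to the matrix $\mathsf M$, whose eigenvalues are distinct. Hence the change is analytic through $\mu=0$, and $\rho_1-\rho_2$ has a simple zero there.

Call a term *transverse* if it has degree at least two in $\zeta_2,\bar\zeta_2$. Degree by degree, remove from (4) all terms that are neither transverse nor functions of $I,\mathcal C,J_1$. The divisors are

$$j_0+j_1\rho_1+j_2\rho_2,\qquad |j_2|\le1,\tag{5}$$

where $|j_1|+|j_2|$ is at most the degree. We obtain a normal form at $J_2=0$ with meromorphic coefficients.

These coefficients expand at $\mu=0$ into those of $K$, with $L_1=I$ and $L_2=\mathcal C-I+J_1$. To see this, complete the normalization. Every term to be removed carries a factor $\mu$, and the only divisors vanishing at $(L^0,\mu=0)$ are multiples of $\rho_1-\rho_2$. So both constructions are exact canonical transformations given by formal power series. The series $1,\rho_1,\rho_2$ are rationally independent, so every formal integral is a function of the actions. The two constructions therefore have the same formal invariant tori. The actions are the periods of the Liouville form on these tori, so the actions and the normal forms agree.

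Let $T$ be the return map of the reduced flow at the periodic orbit belonging to $L^0$. It acts on a five-dimensional section. Put $\Lambda=e^{-2\pi ip/q}$. The next two sections prove the following.

**Proposition.** *For large $q$ and $\mu=\mu_q$, there is no polynomial curve $W(s)$ through the fixed point, with $W'(0)\ne0$, such that*

$$T(W(s))=W(\Lambda s)+O(s^q).\tag{6}$$

*Proof of the Theorem.* At $\mu_q$ we have $0<|\rho_1-\rho_2|<1/q$. Through degree $q$, the only terms with vanishing divisors are therefore

$$c\,\zeta_1^qe^{ip\phi}+\bar c\,\bar\zeta_1^qe^{-ip\phi}.\tag{7}$$

Remove all the other terms through degree $q$. This transformation is holomorphic near $(L^0,\mu_q)$.

Suppose that $c=0$ at this point. Then the surface $I=L_1^0$, $\bar\zeta_1=\zeta_2=\bar\zeta_2=0$ is invariant up to $O(\zeta_1^q)$, and the motion on it is linear to the same accuracy. This contradicts the Proposition. Hence $c\bar c=|c|^2\neq0$.

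Removing (7) adds to the normal form the second-order term

$$-\frac{q\,c\bar c}{\Omega\,(\rho_1-p/q)}\,J_1^{q-1}\tag{8}$$

and nothing of lower degree. Generators of degree greater than $q$ first affect the normal form in degree $2q$. This is because their brackets with its nontransverse part have zero mean, and their brackets with transverse terms vanish at $\zeta_2=\bar\zeta_2=0$.

Thus the coefficients of $J_1^d$ with $d<q-1$ are holomorphic in $(I,\mathcal C,\mu)$ near our point, and that of $J_1^{q-1}$ has the simple pole (8). The pole persists when $(I,\mathcal C)$ is shifted by any constant vector times $J_1$. In particular it is a pole of $K_{q-1}$.

Now fix $\epsilon>0$ and let $|\mu|\le(1-\epsilon)|\mu_q|$. For $0<|j_1+j_2|\le q$, the divisor (5) has modulus at least $|q\rho_0-p|$ at $\mu=0$, because convergents are best approximations. It changes by at most $(1-\epsilon+o(1))|q\rho_0-p|$, so it does not vanish. The divisors with $j_1+j_2=0$ can vanish only at $\mu=0$, where $K$ is regular. This proves (a).

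For (b), suppose that the radius exceeded $|\mu_q|$. The Birkhoff normalization of $\bar H$ is done at fixed $L$. Its only divisors are multiples of the difference of the two secular frequencies, which has no zero in a fixed punctured disc. Then $K_{q-1}$ would be holomorphic at $\mu_q$, contrary to (a).

For (c), the two frequencies of the resonant normal form are $k\cdot n/(k_1+k_2)+O(\mu)$, and $k\cdot n\ne0$. Normalize it at $J_2=0$ as above. The divisors are $j_1$ times the first frequency plus $j_2$ times the second, with $|j_2|\le1$. They have no zeros in a punctured disc independent of $q$. By uniqueness, the result is

$$K\big(L^0+kJ_1/(k_1+k_2),\,J_1,\,0;\,\mu\big).$$

Its coefficient of $J_1^{q-1}$ has the pole (8), and we conclude as in (b). ∎

## THE RETURN MAP NEAR A COMPLEX ENCOUNTER

From now on $\mu=\mu_q$ and $\mathcal C=L_1^0+L_2^0$. Barred and unbarred variables are independent, and a star denotes complex conjugation. We work modulo rotations, on the covering where the synodic angle is single-valued.

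### Coordinates

Let $u_j$ be the position of planet $j$ as a complex number, and $F_j$ its eccentric longitude. Dropping the index,

$$u=a\Big[\Big(1-\frac{\Gamma}{2L}\Big)e^{iF}+\frac{z^2}{2L}e^{-iF}-\mathbf e\Big],\qquad 
\lambda=F+\frac i2\big(\bar{\mathbf e}e^{iF}-\mathbf ee^{-iF}\big),\qquad r=a\frac{\partial\lambda}{\partial F},$$

where $\mathbf e=z\sqrt{2/L}\sqrt{1-\Gamma/2L}$. These formulas are holomorphic for small $z\bar z$, however large $z$ is. They define local coordinates wherever $r\ne0$.

With $P=u_1/u_2$ and $Q=\bar u_1/\bar u_2$, we have

$$H_1=g f^{-1/2}+g_0,\qquad f=1-P,\qquad g=-\frac{Gm_1m_2}{r_2\sqrt{1-Q}},\qquad g_0=\frac{\mathbf p_1\cdot\mathbf p_2}{m_0}.\tag{9}$$

Put $\psi=\lambda_2-\rho(L)(\lambda_1-\lambda_2)$. Define five constants of the Kepler motion by

$$z=e^{i\psi}(x_1\mathbf v_1+x_2\mathbf v_2),\qquad \bar z=e^{-i\psi}(y_1\mathbf v_1+y_2\mathbf v_2),\qquad E=H_0(L)-H_0(L^0),$$

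with $\mathbf v_j$ evaluated at $L^0$. Write $\eta=(x_2,y_1,y_2,E)$.

Then $\Gamma=x_1y_1+x_2y_2$, and $L$ is a function of $\Gamma$ and $E$. At fixed $E$ we have $dL_1=-\rho\,d\Gamma$ and $dL_2=(1+\rho)\,d\Gamma$. Hence

$$\partial\rho/\partial\Gamma<0.\tag{10}$$

We call the set $\eta=0$ the *axis*. On it $L=L^0$ and $\bar z=0$. With $w_j=z_je^{-iF_j}/\sqrt{2L_j}$,

$$u_j=a_je^{iF_j}(1-w_j)^2,\qquad \bar u_j=a_je^{-iF_j},\qquad r_j=a_j(1-w_j),\qquad\lambda_j=F_j-iw_j .$$

Put $w=w_2$ and $v=-w_1$. The signs in $\mathbf v_1$ give $v=\tau Qw$ for a constant $\tau>0$. Substituting in the definitions of $P$ and $x_1$ yields

$$P=\frac{\alpha^2}{Q}\Big(\frac{1+v}{1-w}\Big)^2,\qquad we^{-\gamma w}=\xi,\tag{11}$$

where $\gamma=1+\rho_0+\rho_0\tau Q$ and $\xi$ is a positive constant times $x_1Q^{\rho_0}$.

**Lemma 2.** *There are $Q_*\in(\alpha^2,1)$ and $x_*>0$ with the following properties. Put $Q=Q_*e^{-i\theta}$, $X=x_1/x_*$ and $\delta=|1-X|$. Along the set $-\pi\le\theta\le\pi$, $|X|\le1$, $\eta=0$, the variables $(\theta,X,\eta)$ are local coordinates, and $f,g,g_0$ are holomorphic. On this set*

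$$\operatorname{Re}f\ge0,\qquad |f|\ge{\rm const}\,(\delta+\theta^2),\qquad f=f_1(1-X)+f_2\theta^2+O\big((\delta+\theta^2)^{3/2}\big),\tag{12}$$

*with $f_1,f_2>0$. At the point $\theta=0$, $X=1$, we have $g<0$, and $\dot\theta>0$ for the Kepler flow.*

*Proof.* For $t\ge1$ take $Q=\alpha^2t^2$ and $w=(t-1)/(t+\tau Q)$. Then $(1+v)/(1-w)=t$, so $P=1$.

The Kepler flow has $\dot u_j/u_j=in_j(1+w_j)/(1-w_j)^2$. Thus $\dot P=0$ exactly when

$$n_1(1-v)=n_2(1+w)t^2 .$$

The left side is the larger at $t=1$ and the smaller at $t^2=n_1/n_2$. Choose a root in between, and mark its data with a subscript star.

By (1), $\alpha^2<Q_*<1$. Also $0<v_*,w_*<1$. Since $t_*<n_1/n_2$,

$$1-\gamma_*w_*=\frac{n_1(1-w_*)-n_2(1+v_*)}{n_1-n_2}>0 .$$

So $w_*$ lies on the principal branch of (11),

$$w=\sum_{j\ge1}\frac{j^{j-1}}{j!}\,\gamma^{j-1}\xi^j,$$

and $\gamma_*\xi_*<1/e$. This is a series in $\xi$ and $Q$ with nonnegative coefficients. On the stated set we therefore have $|w|\le w_*$, $|v|\le v_*$ and $|\gamma w|<1$. Hence $r_1r_2\ne0$, and

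$$\dot\theta=\frac{(n_1-n_2)(1-\gamma w)}{(1+v)(1-w)}\ne0 .$$

This proves the assertions on coordinates, holomorphy and signs.

By (11),

$$P=\sum_{j\ge0,\ k\ge-1}c_{jk}X^je^{-i(j\rho_0+k)\theta},\qquad c_{jk}\ge0,\qquad\sum c_{jk}=1,$$

with $c_{0,-1}$ and $c_{1,-1}$ positive. So $|P|\le1$, and $P=1$ only at $\theta=0$, $X=1$. There $\partial_\theta P=0$, by the choice of $t_*$. Taylor's formula gives the expansion in (12), with $f_1=\sum jc_{jk}$ and $f_2=\frac12\sum(j\rho_0+k)^2c_{jk}$. The lower bound follows from $\operatorname{Re}(1-X)\ge0$ and compactness. ∎

We call $\theta=0$, $X=1$, $\eta=0$ the *encounter*. Off the axis we define

$$X=x_1/x_*+b_1x_2+b_2x_1^2y_1+b_3x_1^2y_2+b_4x_1E .$$

The constants are chosen so that $df=-f_1\,dX$ at the encounter. They are real, because $f$ is real when $\theta=0$ and $x_1,\eta$ are real. Our coordinates are now $\theta$ and $Z=(X,\eta)$.

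Let $\Pi$ be the flow map from $\theta=-\pi$ to $\theta=\pi$ along real $\theta$. These two sections are identified by $F_1\mapsto F_1-2\pi$. This identification is the twist $T_0$ that multiplies $X$ and $x_2$ by $e^{-2\pi i\rho}$, multiplies $y_1$ and $y_2$ by $e^{2\pi i\rho}$, and fixes $E$.

Near the circular orbit the equations are holomorphic over the annulus $\alpha^2<|Q|<1$. The annulus contains both our path and the real orbit $|Q|=\alpha$. So $T$ is analytically conjugate to $T_0\circ\Pi$ near the fixed point, and we identify the two.

### The passage through the encounter

Let $\mathcal D_q$ be the polydisc $|X|\le1-1/q$, $|\eta|\le q^{-2/3}$.

**Lemma 3.** *Let $Z^0=(X,\eta)\in\mathcal D_q$ and $Z=Z^0+O(\mu)$. For large $q$, the map $\Pi$ is holomorphic at $Z$, and $\Pi(Z)-Z=O(\mu/\delta)$. If $\eta=0$, then*

$$\Pi(Z)-Z=\mu\Pi_1(X)+O(\mu^2\delta^{-5/2}),\qquad \Pi_1(X)=\frac{\mathbf a}{1-X}+O(\delta^{-1/2}),\tag{13}$$

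*where $\Pi_1$ is holomorphic in the unit disc and independent of $q$. The vector $\mathbf a$ satisfies*

$$\mathbf a_X=0,\qquad \mathbf a_{y_1}\ne0,\qquad \kappa:=2\pi i\,d\rho(\mathbf a)<0,$$

*with $d\rho$ taken at the encounter.*

*Proof.* Put $\sigma(\theta)=\delta+\theta^2$. Since $\partial_\eta f=0$ at the encounter,

$$f(\theta,X,\eta)-f(\theta,X,0)=O\big(|\eta|(\delta+|\theta|+|\eta|)\big)=O(q^{-1/6}\sigma).$$

Hence $|f(\theta,Z^0)|\ge{\rm const}\,\sigma$.

The functions $\theta,f,g$ depend on the positions only, so they Poisson commute. Consequently $\dot\theta$ and $\dot f$ have no singular terms. The equations of motion take the form

$$\frac{dZ}{d\theta}=\mu\big(f^{-3/2}Y_1+f^{-1/2}Y_2+Y_3\big),\qquad \frac{df}{d\theta}=\partial_\theta f+O(\mu).\tag{14}$$

The $Y_j$ are holomorphic in $(\theta,Z,\mu)$, and $Y_1=-g\{Z,f\}/2\dot\theta$.

As long as $|f(\theta,Z(\theta))|\ge\frac12|f(\theta,Z^0)|$, the first equation gives

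$$|Z(\theta)-Z^0|\le O(\mu)\Big(1+\int_{-\pi}^\theta\sigma^{-3/2}\Big)=O(\mu/\delta).$$

The second then gives

$$|f(\theta,Z(\theta))-f(\theta,Z^0)|\le O(\mu)\Big(1+\int_{-\pi}^\theta(\theta-\theta')\,\sigma(\theta')^{-3/2}d\theta'\Big)
=O\big(\mu|\theta|/\delta+\mu\delta^{-1/2}\big)=O(\mu\delta^{-3/2}\sigma).$$

Since $\mu\delta^{-3/2}=O(q^{-1/2})$, the assumed inequality persists up to $\theta=\pi$.

For $\eta=0$, replace $Z(\theta)$ by $Z^0$, and $\mu$ by $0$, inside the parentheses of (14). The error is $O(\mu\delta^{-3/2}\sigma^{-3/2})$, which integrates to $O(\mu\delta^{-5/2})$. This defines $\Pi_1$.

By (12), the remaining integrand differs by $O(1/\sigma)$ from $Y_1\,(f_1(1-X)+f_2\theta^2)^{-3/2}$, with $Y_1$ frozen at the encounter. Now

$$\int_{-\infty}^{\infty}\big(f_1(1-X)+f_2\theta^2\big)^{-3/2}d\theta=\frac{2}{f_1\sqrt{f_2}\,(1-X)} .$$

This gives (13) with $\mathbf a=g\{Z,X\}/(\dot\theta\sqrt{f_2})$, evaluated at the encounter.

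Finally, $\{X,X\}=\{E,X\}=0$ and $\{\Gamma,X\}=\sum_j\partial X/\partial\varpi_j=iX$. Thus $\mathbf a_X=\mathbf a_E=0$, and $d\Gamma(\mathbf a)=x_*\mathbf a_{y_1}$ is a negative multiple of $i$. With (10) this gives $\kappa<0$. ∎

Since $\mu_q<0$, we have $\kappa\mu>0$, as in the example.

### Equations for the invariant curve

Reflection, time reversal and complex conjugation together send a solution $Z(\theta)$ to the solution $Z(-\theta)^*$. Also $T_0(Z^*)^*=T_0^{-1}(Z)$. Therefore $\mathcal R(Z)=\Pi(Z)^*$ is an antiholomorphic involution with $\mathcal RT\mathcal R=T^{-1}$.

The fixed point of $T$ is locally unique on its real energy level, so $\mathcal R$ fixes it. The multipliers $e^{\pm2\pi i\rho_1}$, $e^{\pm2\pi i\rho_2}$, $1$ are simple and of modulus one. Hence $D\mathcal R$ preserves each eigenline. By (2), the eigenlines tend to the coordinate axes of $(x_1,\eta)$ as $\mu\to0$.

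We can therefore make an affine change $\mathcal L={\rm id}+O(\mu)$, analytic in $\mu$, after which:

- the fixed point is $0$;
- $\partial_X$ is an eigenvector of $DT(0)$ with eigenvalue $\Lambda$, and is fixed by $D\mathcal R(0)$;
- each component of $\eta$ is a left eigenvector of $DT(0)$, that of $y_1$ having eigenvalue $\Lambda^{-1}$.

We keep the same letters, and the same formulas for $T_0$ and for $\nu=\rho-\rho_0$. In the new coordinates $T=T_0\circ S$ and $\mathcal R=(S')^*$, where $S(0)=S'(0)=0$. Both $S$ and $S'$ have the form $\Phi\circ\Pi\circ\mathcal L$, with $\Phi={\rm id}+O(\mu)$ analytic in $\mu$ and holomorphic on a fixed neighborhood of $\{|X|\le1,\ \eta=0\}$. So both satisfy the estimates of Lemma 3 on $\mathcal D_q$, with the same $\mathbf a$.

Put $\eta=X\chi$. A sequence of functions $F(X,\chi)$, holomorphic on $\mathcal D_q$, will be called *admissible with residue $c$* if

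$$F(0,0)=0,\qquad F=O(1/\delta),\qquad F(X,0)=F^0(X)+O(\mu\delta^{-5/2}),\qquad F^0=\frac{c}{1-X}+O(\delta^{-1/2}),$$

where $F^0$ is holomorphic in the unit disc and independent of $q$.

The functions $\nu$ and $X^{l_j}\chi_j$ are invariant under $T_0$, where $l_j=0,2,2,1$ for $x_2,y_1,y_2,E$ respectively. Expanding in $\mu/\delta=O(1/q)$, we obtain

$$\begin{aligned}
\nu\circ T&=\nu+\mu A, & X\circ T&=\Lambda X\exp(-2\pi i\,\nu\circ T+\mu B),\\
X\circ S'&=X\exp(\mu B'),\qquad & (X^{l_j}\chi_j)\circ T&=X^{l_j}(\kappa_j\chi_j+\mu C_j).
\end{aligned}\tag{15}$$

All of $A,B,B',C_j$ are admissible. The divisions by $X$ are harmless, by $S(0)=S'(0)=0$ and the maximum principle on $|X|\le\frac12$. The residue of $A$ is $\kappa/2\pi i$, those of $B$ and $B'$ are zero, and that of $C_{y_1}$ is $\mathbf a_{y_1}\neq0$.

The constants $\kappa_j=1+O(\mu)$ are chosen so that $C_j(0,\chi)=O(|\chi|^2)$. This is possible because the components of $\eta$ are left eigenvectors. In particular $\kappa_{y_1}=1$.

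Suppose now that $W$ satisfies (6). Normalize it by $W'(0)=\partial_X$, and write it as $X=se^{U(s)}$, $\chi=\chi(s)$, with $U(0)=\chi(0)=0$. Put $d_m=|1-\Lambda^m|$. Eliminating $\nu$ from (15) gives, for $1\le m\le q-2$,

$$d_m^2\,U_m=\mu\big[2\pi iA_m+(\Lambda^{-m}-1)B_m\big],\tag{16}$$

$$(\Lambda^{m+l_j}-\kappa_j)\,(\chi_je^{l_jU})_m=\mu\,(e^{l_jU}C_j)_m .\tag{17}$$

The functions on the right are evaluated along the curve.

The curve is unique through degree $q-2$, since $\Lambda^m$ is not a multiplier for $2\le m\le q-2$. The curve $\mathcal R(W(s^*))$ satisfies the same equation and normalization, so the two agree to that degree. Hence

$$-2i\operatorname{Im}U_m=\mu B'_m,\qquad 1\le m\le q-3.\tag{18}$$

## POSITIVITY AND THE PROOF OF THE PROPOSITION

We measure all errors against weights built from the curve itself. We shall use

$$\sum_{m=1}^{q-1}d_m^{-2}=O(q^2),\qquad \sum_{m=1}^{q-1}d_m^{-1}=O(q\log q).\tag{19}$$

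Given a polynomial $U$ with $U(0)=0$, define

$$V=\sum_m\max(\operatorname{Re}U_m,0)\,s^m,\qquad \hat X=se^V,\qquad \sum_m h_ms^m=\frac1{1-\hat X},\qquad \|\varphi\|=\sum_{m\le q}\frac{|\varphi_m|}{h_m}.$$

The weight $h_m\ge1$ depends only on $U_1,\dots,U_{m-1}$. It is a sum over compositions of $m$, and concatenating compositions gives $h_jh_k\le h_{j+k}$. Hence the norm is submultiplicative. Moreover, if $|\varphi'_m|\le h_m$ for all $m\le q$, then $|(\varphi\varphi')_m|\le\|\varphi\|h_m$.

Fix a constant $M$. A pair of polynomials $U,\chi$, of degree less than $q$ and without constant terms, is *tame* if

$$|U_m|\le M|\mu|\frac{h_m}{d_m^2},\qquad \|U-V\|\le\frac1{10q},\qquad \max_j\|\chi_j\|\le q^{-5/6}.\tag{20}$$

By (19), a tame pair satisfies

$$\|U\|=O(1),\qquad \|U(\Lambda s)-U(s)\|=O(q^{-1}\log q).\tag{21}$$

**Lemma 4.** *Let $F$ be admissible with residue $c$. There is a constant $M_F$, independent of $M$, with the following property. For each $\epsilon>0$ and all sufficiently large fixed $N$, the following hold for large $q$, all tame pairs and $1\le m\le q$:*

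$$|F_m|\le M_Fh_m,\qquad \Big|\frac{F_m}{h_m}-c\Big|\le\frac{|c|}9+\epsilon+M_F\,t_m.\tag{22}$$

*Here $F_m$ is the coefficient of $s^m$ in $F(X,\chi)$, with $X=se^U$, and*

$$t_m=\frac1{h_m}\sum_{k=1}^{N-1}|(X^k)_m| .$$

*Moreover $\sum_{m\le q}t_m=O(1)$. There is also $\delta_N>0$ such that $t_m=o(1)$ uniformly for $d_m\le\delta_N$.*

*Proof.* Write $F=\sum F_{k\mathbf n}X^k\chi^{\mathbf n}$. Cauchy's formula on $|X|=1-1/q$ gives, for $k\le q$,

$$|F_{k\mathbf n}|\le O(\log q)\,q^{2|\mathbf n|/3},\qquad F_{k0}=c+\epsilon_k+O(q^{-1/2}).$$

The $\epsilon_k$ are the Taylor coefficients of $F^0-c/(1-X)$. This function is $O(\delta^{-1/2})$, so it lies in the Hardy space $H^1$, and $\epsilon_k\to0$.

We have $X^k=\hat X^ke^{k(U-V)}$, and $\sum_k(\hat X^k)_m=h_m$. By (20),

$$\sum_{k\le q}\big|(X^k-\hat X^k)_m\big|\le(e^{1/10}-1)h_m<h_m/9 .$$

The terms with $\mathbf n\ne0$ therefore contribute at most

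$$O(\log q)\sum_{\mathbf n\ne0}q^{-|\mathbf n|/6}\,h_m=o(h_m).$$

The terms with $\mathbf n=0$ give (22), once we separate $k<N$ from $k\ge N$ and take $\sup_{k\ge N}|\epsilon_k|\le\epsilon/2$.

For fixed $k$, (21) gives $\|X^k\|=O(1)$, and so $\sum t_m=O(1)$. It also gives

$$(\Lambda^m-\Lambda^k)(X^k)_m=\Lambda^k\Big(X^k\big(e^{k[U(\Lambda s)-U(s)]}-1\big)\Big)_m=o(h_m).$$

Since $\Lambda\to e^{-2\pi i\rho_0}$ and $\rho_0$ is irrational, we may take $\delta_N=\frac12\min_{1\le k<N}|1-e^{-2\pi ik\rho_0}|$. ∎

*Proof of the Proposition.* Take $M=2\pi M_A+2M_B$. Choose $\epsilon$ small, then $N$ large, then $q$ large. Let a superscript $[n]$ denote truncation at degree $n$.

We show by induction that $(U^{[n]},\chi^{[n]})$ is tame for $n\le q-3$. This is trivial for $n=0$. Assume it for $n-1$. The weights $h_m$ with $m\le n$ are then already determined. All constants below are independent of $n$.

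*The bound on $\chi$.* Since $C_j(0,\chi)=O(|\chi|^2)$, the right side of (17) for $m\le n$ involves only $U^{[n-1]}$ and $\chi^{[n-1]}$. By (21) and (22) it is $O(\mu h_m)$.

Also $1\le m+l_j\le q-1$, so $|\Lambda^{m+l_j}-\kappa_j|\ge\frac12d_{m+l_j}$. By (19), the truncation of $\chi_je^{l_jU}$ at degree $n$ has norm $O(q^{-1}\log q)$. Multiplying by $\exp(-l_jU^{[n-1]})$ gives the same bound for $\chi_j^{[n]}$. Thus $(U^{[n-1]},\chi^{[n]})$ is tame.

*The upper bound on $U$.* For $m\le n$, the coefficients $A_m,B_m,B'_m$ involve only this last pair. Equations (16) and (22) give the first inequality in (20).

*The negative part of $U$.* Since $\kappa\mu>0$ and $B$ has residue zero, (16) and (22) also give

$$\frac{d_m^2\operatorname{Re}U_m}{|\mu|h_m}\ge\frac{|\kappa|}2-Mt_m .$$

So $\operatorname{Re}U_m<0$ forces $t_m>|\kappa|/2M$. By Lemma 4 there are only $O(1)$ such indices, and each has $d_m>\delta_N$. At these indices $|U_m|/h_m=O(\mu)$. The negative real parts thus contribute $O(q^{-2})$ to $\|U^{[n]}-V^{[n]}\|$.

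*The imaginary part of $U$.* Since $B'$ has residue zero, (18) and (22) give

$$2\sum_{m\le n}\frac{|\operatorname{Im}U_m|}{h_m}\le|\mu|\,(\epsilon q+O(1))\le\frac1{10q},$$

because $\mu=O(q^{-2})$ and $\epsilon$ is small. With the previous step this gives the second inequality in (20), and completes the induction.

*The contradiction.* Take (17) for the component $y_1$ at $m=q-2$. The factor on the left is $\Lambda^q-1=0$. Hence

$$(X^2C_{y_1})_q=0 .$$

This coefficient involves only the tame pair $(U^{[q-3]},\chi^{[q-3]})$. The function $X^2C_{y_1}$ is admissible with residue $\mathbf a_{y_1}$. Since $d_q=0$, we have $t_q=o(1)$. Now (22) gives

$$|\mathbf a_{y_1}|\le|\mathbf a_{y_1}|/9+\epsilon+o(1),$$

which is false for small $\epsilon$, because $\mathbf a_{y_1}\neq0$. ∎

## THE PLACE OF THE GREAT INEQUALITY

For Jupiter and Saturn, $\rho_0\approx0.674$ and $\rho'>0$. The GI corresponds to the convergent $2/3$, which lies below $\rho_0$. The Theorem is asymptotic in $q$ and does not itself cover $q=3$. Formula (8) nevertheless suggests a pole in degree four at a negative value of $\mu$. This agrees with Table 2 of Varadi *et al.* (1993), where the GI corrections in degree four have opposite signs at the second and third orders. A resonant normal form is designed to remove this singularity, but by part (c) the poles of the later convergents remain.

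The conclusion does not depend on keeping the masses unexpanded in $H_0$. Suppose that the planetary masses are $\mu m_j$ and the momenta are rescaled accordingly. Then $H_0$ has masses $m_j$ and attraction constant $Gm_0$, and $g_0$ becomes $|\mathbf p_1+\mathbf p_2|^2/2m_0$. The matrix $\mathsf M$ is unchanged, and $(n_1-n_2)\rho'$ gains the term $\rho_0n_1(m_1-m_2)/m_0$. This term is positive when $L_1\ge L_2$. No other step uses more than the regularity and symmetries of $g_0$, so the Theorem holds for this expansion too.

The result has limits. We have not treated the one possible value of $L_1/L_2<1$ at which $\rho'$ vanishes, nor resonant normal forms built at an exactly rational ratio of mean motions. We have not estimated the degree at which the radius of convergence falls below one. The Theorem also does not detract from the accuracy of low-order truncations, and it does not imply chaos for the actual planets. It shows that neither the secular series nor its resonant version can be summed as a convergent power series.

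## REFERENCES

Alnajjarine, A., Mogavero, F. and Laskar, J., 2025, Numerical approach to second-order canonical perturbation theory in the planetary 3-body problem: Application to exoplanets, arXiv:2506.13745

Arnold, V. I., Kozlov, V. V. and Neishtadt, A. I., 2006, "Mathematical Aspects of Classical and Celestial Mechanics", 3rd ed., Springer, Berlin

Davie, A. M., 1994, The critical function for the semistandard map, *Nonlinearity* 7:219

Falcolini, C. and Zaccaria, D., 2025, On the analytic properties of the perturbing function in the PCR3Body problem, arXiv:2508.10621

Fayad, B., 2023, Lyapunov unstable elliptic equilibria, *J. Amer. Math. Soc.* 36:81

Garay, M. and van Straten, D., 2026, The Hamiltonian normal form, arXiv:2605.20909

Gong, X., 2012, Existence of divergent Birkhoff normal forms of Hamiltonian functions, *Illinois J. Math.* 56:85

Greene, J. M. and Percival, I. C., 1981, Hamiltonian maps in the complex plane, *Physica D* 3:530

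Krikorian, R., 2022, On the divergence of Birkhoff normal forms, *Publ. Math. IHÉS* 135:1

Laskar, J., 1988, Secular evolution of the Solar System over 10 million years, *Astron. Astrophys.* 198:341

Laskar, J. and Robutel, P., 1995, Stability of the planetary three-body problem. I. Expansion of the planetary Hamiltonian, *Celest. Mech. Dyn. Astron.* 62:193

Locatelli, U. and Giorgilli, A., 2000, Invariant tori in the secular motions of the three-body planetary systems, *Celest. Mech. Dyn. Astron.* 78:47

Moser, J., 1967, Convergent series expansions for quasi-periodic motions, *Math. Ann.* 169:136

Murray, C. D. and Dermott, S. F., 1999, "Solar System Dynamics", Cambridge University Press, Cambridge

Pérez-Marco, R., 2003, Convergence or generic divergence of the Birkhoff normal form, *Ann. of Math.* 157:557

Poincaré, H., 1892, 1893, "Les Méthodes Nouvelles de la Mécanique Céleste", Vols. I and II, Gauthier-Villars, Paris

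Varadi, F., Ghil, M. and Kaula, W. M., 1993, The great inequality in a Hamiltonian planetary theory, arXiv:chao-dyn/9311011
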